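\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation and standard tools}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\bt}{\boldsymbol{\tau}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
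\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}

\title[The density of square-free values]
{The density of square-free values of polynomials of degree $d$ in $d^{O(\log\log d)}$ variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an integer polynomial of degree $d$ takes square-free values with the conjectured frequency if its leading form is non-singular and has at least $d^{2\log\log d+C}$ variables. Here $C$ is an absolute constant.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

The square-free values problem asks how often an integer polynomial avoids the square of every prime. Polynomials of small degree in one or two variables were treated by Estermann~\cite{Est}, Hooley~\cite{Hoo} and Greaves~\cite{Gre}. Granville~\cite{Gra} deduced the general one-variable case from the $abc$ conjecture. Under the same hypothesis, Poonen~\cite{Poo} dealt with any number of variables, for a weaker notion of density than the one below.

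For $f\in\Z[x_1,\dots,x_n]$ and $P\geq1$ let
\[
N(f,P):=\#\{\x\in\Z^n\cap[-P,P]^n: f(\x)\text{ is square-free}\},
\]
and let $\nu(q)$ be the number of solutions of $f(\x)\equiv0\pmod q$. If $f$ has no repeated factor, the conjecture is that
\begin{equation}\label{eq:conj}
N(f,P)=c_f(2P)^n+o(P^n),\qquad c_f:=\prod_p\Big(1-\frac{\nu(p^2)}{p^{2n}}\Big).
\end{equation}
The difficulty lies with the primes $p>P$. If $f$ has degree $d$, then $f(\x)$ can be divisible by $p^2$ for $p$ as large as $P^{d/2}$, and a box of side $P$ is far too small to be equidistributed modulo such a square.

For irreducible polynomials of large degree, the unconditional results on~\eqref{eq:conj} that we know of are of two kinds:
\begin{itemize}
\item $f$ has a special algebraic structure, as do discriminants (Bhargava~\cite{Bha}, Bhargava--Shankar--Wang~\cite{BSW}) and decomposable forms (Xiao~\cite{Xia});
\item the number of variables is exponential in $d$ (Destagnol--Sofos~\cite{DS}).
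\end{itemize}
In this article we keep the generality of the second kind and lower the number of variables to $d^{O(\log\log d)}$.

\subsection{The setting and the main results}\label{s:setting}
Fix an integer $d\geq2$. Let $F=(F_1,\dots,F_R)$ be a tuple of polynomials of degree at most $d$ in $\Z[x_1,\dots,x_N]$, and write $F^\sharp$ for the tuple of their homogeneous parts of degree $d$. We define the \emph{rank} of $F$ by
\[
\rho(F):=\min_{\lambda\in\C^R\setminus\{0\}}\ \codim\big\{\x\in\A^N_\C:\nabla(\lambda\cdot F^\sharp)(\x)=0\big\}.
\]
For a single polynomial this is the quantity that governs Birch's theorem~\cite{Bir}. It equals the number of variables when the leading form is non-singular.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that~\eqref{eq:conj} holds for every $f\in\Z[x_1,\dots,x_n]$ of degree $d\geq2$ with
\begin{equation}\label{eq:rank}
\rho(f)\geq d^{\,2\log\log d+C}.
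\end{equation}
\end{theorem}

The constant $c_f$ is positive unless the square of some prime divides every value of $f$; see Theorem~\ref{thm:const}. The proof of Theorem~\ref{thm:main} is completed in \S\ref{s:proofmain}. It rests on the following statement, which says that a system of large rank takes almost as many values as their size permits.

\begin{theorem}\label{thm:values}
For each $\eps>0$ there is a constant $C(\eps)$ with the following property. Let $F$ be as above, assume that
\[
\rho(F)\geq R\,d^{\,2\log\log d+C(\eps)},
\]
and let $\gamma>0$. If $P$ is large enough in terms of $F,\eps$ and $\gamma$, then every set $E\subset\Z^N\cap[-P,P]^N$ with $\#E\geq\gamma P^N$ satisfies
\[
\#F(E)\geq P^{(1-\eps)Rd}.
\]
\end{theorem}

The main idea is to apply Theorem~\ref{thm:values} to the restrictions of $f$ to lines. These give very many polynomials in one variable. A lattice argument shows that far fewer irreducible polynomials in one variable can have large square divisors at many small arguments.

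The closest earlier result is that of Destagnol and Sofos~\cite{DS}. Using the circle method, they prove~\eqref{eq:conj} with a power saving when $\rho(f)>\max\{1,\frac13(d-1)2^d\}$. As far as we know, the published refinements of Birch's theorem over $\Q$, such as~\cite{BP} and~\cite{DW}, all require exponentially many variables. Over function fields, Hase-Liu~\cite{HL} has recently shown that quadratically many suffice under conditions on the constant field. Without any assumption on the rank, Lapkova and Xiao~\cite{LX} obtain the density of $k$-free values for $k\geq(3d+1)/4$.

\subsection{The exponent $\log\log d$}\label{s:exponent}
Let us explain informally where~\eqref{eq:rank} comes from. Suppose that $F(\x)$ modulo a perfect power $r^m$ nearly determines $F(\x)$ modulo an integer $q$ coprime to $r$. On a line whose points are congruent modulo $r$, the system $F$ has degree less than $m$ modulo $r^m$, but it still has degree $d$ modulo $q$. So if the restrictions of $F$ to lines are well distributed modulo $q$, we reach a contradiction as soon as $m\log r^m$ is small compared with $d\log q$.

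This turns a statement for moduli of size $P^{K}$ into one for moduli of size roughly $P^{\sqrt{Kd}}$, and it multiplies the number of polynomials by $d+1$. We start from $K=1$, where only the Jacobian is needed. After $O(\log\log d)$ steps $K$ is comparable with $d$. A bounded number of further steps, with lines replaced by families of higher dimension, bring $K$ close to $d$.

Several of the ingredients are classical. The truncation of Taylor expansions to powerful moduli goes back to Postnikov~\cite{Pos}, and it was recently used for Waring's problem by Chow and Dietmann~\cite{CD}. Passing to congruent points in order to remove one modulus and keep another is the principle behind Heath-Brown's $q$-analogue of van der Corput's method~\cite{HB}. Our bookkeeping is a pointwise form of the chain rule for entropy, and polynomial interpolation is used for a related purpose by Dvir and Wigderson~\cite{DvW}. Lattices were brought into the square-free sieve by Greaves~\cite{Gre}.

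\begin{remark}
The bound~\eqref{eq:rank} falls short of being polynomial in $d$, and we give no rate of convergence in~\eqref{eq:conj}. We have not optimised $C$, so the result of~\cite{DS} remains stronger for small $d$. No input of $abc$ or Bombieri--Lang type is used.
\end{remark}

\begin{notation}
The letters $p$ and $\ell$ denote primes. Implied constants may depend on the fixed polynomials $f$ and $F$. We identify an integer polynomial in one variable, of degree at most $d$, with its coefficient vector in $\Z^{d+1}$, and $\|\cdot\|$ is the Euclidean norm. Three standard facts will be needed.

\emph{The Schwartz--Zippel lemma.} Evaluate a non-zero polynomial of total degree at most $D$ over a field at independent random elements, none of which takes any given value with probability more than $\beta$. Then it vanishes with probability at most $D\beta$.

\emph{Lattice points} \cite[Ch.~12]{Dav}. If a non-zero subgroup $\Gamma\subset\Z^{d+1}$ is generated by vectors of norm at most $B$, then
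\begin{equation}\label{eq:lattice}
\#\{h\in\Gamma:\|h\|\leq B\}\asymp_d V(\Gamma),\qquad\text{where } V(\Gamma):=\frac{B^{\rk\Gamma}}{\det\Gamma}.
\end{equation}

\emph{Hilbert's irreducibility theorem} (\cite{Coh}, \cite[Ch.~9 and 13]{Ser}). Let $H\in\Z[y_1,\dots,y_m,X]$ have degree $d$ in $X$ and be irreducible over $\Q(y_1,\dots,y_m)$. Then $H(\y,X)$ is irreducible of degree $d$ over $\Q$ for all but $o(P^m)$ points $\y\in\Z^m\cap[-P,P]^m$.
\end{notation}

\section{Using restrictions to lines for the square-free sieve}\label{s:lines}

Throughout this section $f\in\Z[x_1,\dots,x_n]$ has degree $d\geq2$ and $\rho(f)\geq3$. Let $\cB:=\Z^n\cap[-P,P]^n$, and for $0<y,z\leq\infty$ let
\[
\cE(y,z):=\{\x\in\cB: p^2\mid f(\x)\text{ for some prime } p \text{ with } y<p\leq z\}.
\]
We first dispose of the small primes in the usual way.

\begin{lemma}\label{lem:small}
We have $\nu(p^2)\ll p^{2n-2}$. If $\#\cE(P^{1/2},\infty)=o(P^n)$, then~\eqref{eq:conj} holds.
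\end{lemma}

\begin{proof}
The points at infinity of the variety $\nabla f=0$ satisfy $\nabla f^\sharp=0$. This variety therefore has dimension at most $n-2$, and it has $O(p^{n-2})$ points modulo $p$. The congruence $f\equiv0\pmod p$ has $O(p^{n-1})$ solutions. A non-singular solution lifts to $p^{n-1}$ solutions modulo $p^2$, and a singular one to at most $p^n$. This gives the first assertion.

It follows that $\#\cE(y,P^{1/2})\ll\sum_{p>y}P^n/p^2\ll P^n/y$. For fixed $y\geq2$, the Chinese remainder theorem shows that the number of $\x\in\cB$ with $p^2\nmid f(\x)$ for all $p\leq y$ is
\[
(2P)^n\prod_{p\leq y}\Big(1-\frac{\nu(p^2)}{p^{2n}}\Big)+O_y(P^{n-1}).
\]
Now let $P\to\infty$, and then $y\to\infty$.
\end{proof}

For $B,Y,T\geq1$ let $\cG(B,Y,T)$ be the set of $g\in\Z[X]$ with the following properties:
\begin{enumerate}
\item[(i)] $g$ has degree $d$, is irreducible over $\Q$ and satisfies $\|g\|\leq B$;
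\item[(ii)] no prime $p>B^{1/(3d)}$ divides all the coefficients of $g$;
\item[(iii)] for more than $6d^3$ integers $t\in[1,T]$, the value $g(t)$ is divisible by the square of a prime in $(B^{1/(3d)},Y]$.
\end{enumerate}
For $\x,\vv\in\cB$ put $g_{\x,\vv}(X):=f(\x+X\vv)$. We fix $c_1=c_1(f)\geq1$ such that $\|g_{\x,\vv}\|\leq c_1P^d$ for all $P\geq 1$ and all such $\x,\vv$. The next lemma shows that a failure of~\eqref{eq:conj} is visible on many lines.

\begin{lemma}\label{lem:lines}
Let $0<\gamma\leq1$. There exist $T\geq1$ and $\gamma'>0$ such that the following holds for all large $P$ and all $Y\geq1$. If $\#\cE(P^{1/2},Y)\geq\gamma\#\cB$, then $g_{\x,\vv}\in\cG(c_1P^d,Y,T)$ for at least $\gamma'P^{2n}$ pairs $(\x,\vv)\in\cB^2$.
\end{lemma}

\begin{proof}
Put $T:=\lceil25d^3/\gamma\rceil$, and restrict attention to those $\vv$ whose coordinates are at most $\gamma P/(4nT)$ in absolute value. For each integer $t\in[1,T]$, the translate $\cB+t\vv$ misses at most $\frac\gamma4\#\cB$ points of $\cB$. Hence $\x+t\vv\in\cE(P^{1/2},Y)$ for at least $\frac\gamma2\#\cB$ points $\x\in\cB$. By averaging, a proportion at least $\gamma/4$ of our pairs $(\x,\vv)$ satisfy $\x+t\vv\in\cE(P^{1/2},Y)$ for at least $\gamma T/4>6d^3$ values of $t$. Since $(c_1P^d)^{1/(3d)}<P^{1/2}$ for large $P$, property (iii) holds for $\gg_\gamma P^{2n}$ pairs.

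It remains to show that (i) and (ii) fail for only $o(P^{2n})$ pairs in $\cB^2$. If $f^\sharp$ were reducible, its gradient would vanish on the common zeros of two factors, contradicting $\rho(f)\geq3$. Thus $f$ is irreducible. The substitution $\x\mapsto\x+X\vv$ is an automorphism of $\Q[\x,\vv,X]$, so $f(\x+X\vv)$ is irreducible in that ring. It has degree $d$ in $X$, and so it is irreducible over $\Q(\x,\vv)$. Hilbert's theorem now deals with (i).

If (ii) fails, some prime $p>P^{1/3}$ divides both $f(\x)$ and $f(\x+\vv)$. There are $O(P^{n-1})$ points $\x\in\cB$ with $f(\x)=0$. For any other $\x$ there are $O(1)$ choices for $p$. For each of them, the Schwartz--Zippel lemma modulo $p$ leaves $O(P^{n-1/3})$ choices for $\vv$.
\end{proof}

There are about $B^{d+1}$ polynomials satisfying (i). When $Y$ is a small power of $B$, the set $\cG(B,Y,T)$ is not much larger than the square root of this. The reason is that naming a prime $p$ costs a factor $p$, while a congruence modulo $p^2$ saves a factor $p^2$. Irreducibility is what ensures that new congruences are always available.

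\begin{lemma}\label{lem:count}
If $B$ is large enough in terms of $d$ and $T$, then
\[
\#\cG(B,Y,T)\ll_{d,T}B^{(d+3)/2}\,Y^d.
\]
\end{lemma}

\begin{proof}
Let $g\in\cG(B,Y,T)$. We construct subgroups $\Z^{d+1}=\Gamma_0\supset\Gamma_1\supset\cdots$, each containing $g$ and generated by vectors of norm at most $B$. We stop on reaching a group of rank one.

Suppose that $\rk\Gamma_j\geq2$. Then there is an $h\in\Gamma_j$ with $\|h\|\leq B$ that is not a rational multiple of $g$. By (i), the polynomials $g$ and $h$ are coprime. Their resultant is therefore a non-zero integer, and by Hadamard's inequality it has absolute value at most $B^{2d}$. So it has at most $6d^2$ prime factors exceeding $B^{1/(3d)}$. These primes are larger than $T$, and by (ii) each of them divides $g(t)$ for at most $d$ integers $t\in[1,T]$. By (iii), we can therefore find an integer $t_j\in[1,T]$ and a prime $p_j\in(B^{1/(3d)},Y]$ such that $p_j^2\mid g(t_j)$ and $p_j$ does not divide the resultant.

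The resultant lies in the ideal $(g,h)$ of $\Z[X]$, so $p_j\nmid h(t_j)$. Consequently
\[
\Gamma_j':=\{h'\in\Gamma_j:p_j^2\mid h'(t_j)\}
\]
has index $p_j^2$ in $\Gamma_j$. We let $\Gamma_{j+1}$ be generated by the vectors of $\Gamma_j'$ of norm at most $B$. It contains $g$.

If $\rk\Gamma_{j+1}=\rk\Gamma_j$, then $V(\Gamma_{j+1})\leq V(\Gamma_j)/p_j^2$. Otherwise the rank drops, which happens at most $d$ times, and then $V(\Gamma_{j+1})\ll_dV(\Gamma_j)$ by~\eqref{eq:lattice}. We have $V(\Gamma_0)=B^{d+1}$ and $V(\Gamma_j)\gg_d1$ for every $j$. Hence the product of the $p_j^2$ over the steps that preserve the rank is $O_d(B^{d+1})$. Since $p_j>B^{1/(3d)}$, the construction stops after $O_d(1)$ steps, and
\[
\prod_jp_j\ll_dB^{(d+1)/2}Y^d.
\]
The number of possible sequences $(t_j,p_j)_j$ is thus $O_{d,T}(B^{(d+1)/2}Y^d)$. Each sequence determines the final group, which has rank one and so contains at most $2B+1$ vectors of norm at most $B$. One of these vectors is $g$.
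\end{proof}

\section{Polynomial values modulo powerful integers}\label{s:powerful}

To contradict Lemma~\ref{lem:count} we need a lower bound for the number of different polynomials $g_{\x,\vv}$. This section contains the inductive step behind that bound. Here $F$ denotes a tuple of $R$ integer \emph{forms} of degree $d\geq2$ in $N$ variables.

Let $\cD F$ be the tuple of $R(d+1)$ forms in $2N$ variables given by
\[
\cD F(\x,\y):=\big(F(\x+\tau\y)\big)_{0\leq\tau\leq d}.
\]
The $L$-fold iterate $\cD^LF$ has variables $\w=(\w_S)_{S\subset\{1,\dots,L\}}$, where each $\w_S$ has $N$ coordinates. Its components are those of $F(\w(\bt))$ for $\bt\in\{0,\dots,d\}^L$, where
\[
\w(\bt):=\sum_S\Big(\prod_{i\in S}\tau_i\Big)\w_S.
\]

\begin{lemma}\label{lem:rank}
We have $\rho(\cD F)\geq\rho(F)$. If $\rho(F)\geq R$, then some $R\times R$ minor of the Jacobian matrix of $F$ is a non-zero form.
\end{lemma}

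\begin{proof}
Let $H(\x,\y)=\sum_{\tau=0}^d\lambda_\tau\cdot F(\x+\tau\y)$, where the $\lambda_\tau\in\C^R$ are not all zero. The binary forms $(a+\tau b)^d$ with $0\leq\tau\leq d$ are linearly independent. We may therefore fix $a,b\in\C$ with
\[
\lambda:=\sum_{\tau=0}^d(a+\tau b)^d\lambda_\tau\neq0.
\]
Then $H(a\z,b\z)=\lambda\cdot F(\z)$. Hence the cone $\nabla H=0$ meets the $N$-dimensional linear space $\{(a\z,b\z)\}$ in a set of dimension at most $N-\rho(F)$. Every component of the cone contains the origin, so the cone has dimension at most $2N-\rho(F)$. This proves the first claim.

For the second, the variety of $(\lambda,\x)\in\mathbb{P}^{R-1}\times\A^N$ with $\nabla(\lambda\cdot F)(\x)=0$ has dimension at most $R-1+N-\rho(F)<N$. Its projection to $\A^N$ is therefore not surjective.
\end{proof}

We now describe the statement that will be iterated. Let $Z$ be a large real parameter and put $U:=Z^{d!}$. A \emph{modulus of length $k$} is an integer
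\[
q=(\ell_1\cdots\ell_k)^{d!},
\]
where $\ell_1,\dots,\ell_k$ are distinct primes in $[Z,2Z]$. Note that $U^k\leq q\ll_{d,k}U^k$. A \emph{model of $F$ modulo $q$} is a tuple $\Phi$ of integer polynomials of degree at most $d$ such that $\Phi^\sharp=cF$ for some integer $c$ coprime to $q$. The terms of lower degree in $\Phi$ are arbitrary. Finally, let $\Omega_N(s):=\Z^N\cap[-U^s,U^s]^N$.

\begin{definition}\label{def:P}
We say that $F$ has property $\cP(k,s,\eta)$ if for all $\gamma,\delta>0$ there exists $Z_0$ such that the following holds for $Z\geq Z_0$. For every modulus $q$ of length $k$, every model $\Phi$ of $F$ modulo $q$, and every $E\subset\Omega_N(s)$ with $\#E\geq\gamma\#\Omega_N(s)$, the tuple $\Phi$ takes at least
\[
U^{(1-\eta)Rk-\delta}
\]
values modulo $q$ on $E$.
\end{definition}

It is essential that $Z_0$ does not depend on $\Phi$. The induction begins with moduli that are smaller than the box.

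\begin{lemma}\label{lem:base}
If $\rho(F)\geq R$, then $F$ has property $\cP(1,s,0)$ for every $s>1$.
\end{lemma}

\begin{proof}
Write $q=\ell^{d!}$ and $\Omega=\Omega_N(s)$. For large $Z$ we have $q\leq U^s$. By Lemma~\ref{lem:rank} we may assume that the Jacobian determinant $\Delta_F$ of $F$ with respect to the first $R$ variables is non-zero. The corresponding determinant $\Delta_\Phi$ has degree $R(d-1)$, with leading form $c^R\Delta_F$. It is therefore non-zero modulo $\ell$ once $Z$ is large in terms of $F$. By the Schwartz--Zippel lemma, at least $\frac\gamma2\#\Omega$ points $\x\in E$ satisfy $\ell\nmid\Delta_\Phi(\x)$, provided that $Z$ is large in terms of $F$ and $\gamma$.

Fix a vector $\mathbf{a}\in(\Z/q\Z)^R$ and the last $N-R$ coordinates of $\x$ modulo $q$. By B\'ezout's theorem, the system $\Phi(\x)\equiv\mathbf{a}\pmod\ell$ has at most $d^R$ solutions with $\ell\nmid\Delta_\Phi(\x)$. By Hensel's lemma, each of them lifts to a unique solution modulo $q$. So there are at most $d^Rq^{N-R}$ classes $\x$ modulo $q$ with $\Phi(\x)\equiv\mathbf{a}\pmod q$ and $\ell\nmid\Delta_\Phi(\x)$. Each class contains $O(\#\Omega/q^N)$ points of $\Omega$. Hence $\Phi$ takes $\gg\gamma q^R\geq\gamma U^R$ values modulo $q$ on $E$.
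\end{proof}

The next result is the heart of the paper. It multiplies the length of the modulus by $b$.

\begin{proposition}\label{prop:step}
Let $b,k,L,m$ be positive integers with $m\leq d$. Let $s>0$, $\eta\geq0$ and
\[
s'>s+\frac{bk}{m},\qquad\eta':=\eta+b\Big(\frac{m}{d+1}\Big)^L.
\]
If $\cD^LF$ has property $\cP(k,s,\eta)$, then $F$ has property $\cP(bk,s',\eta')$.
\end{proposition}

\begin{proof}
Fix $\gamma,\delta>0$. Let $q$ be a modulus of length $bk$ and let $\Phi$ be a model of $F$ modulo $q$, with $\Phi^\sharp=cF$. Implied constants and lower bounds for $Z$ may depend on $F,\gamma,\delta$ and the parameters in the statement, but not on $q$ or $\Phi$. Put
\[
\Omega:=\Omega_N(s'),\qquad M:=(d+1)^L,\qquad h:=(1-\eta')Rk-\frac{\delta}{2b},\qquad\gamma_1:=\frac{\gamma}{2b}.
\]

Write $q=q_1\cdots q_b$ with pairwise coprime moduli $q_i$ of length $k$. Let $Q_0:=1$ and $Q_i:=q_1\cdots q_i$. For $\x\in\Omega$ let $\pi_i(\x)$ be the proportion of $\x'\in\Omega$ with $\Phi(\x')\equiv\Phi(\x)\pmod{Q_i}$, so that $\pi_0(\x)=1$. For $1\leq i\leq b$ define
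\[
E_i:=\{\x\in\Omega:\pi_i(\x)\geq U^{-h}\pi_{i-1}(\x)\}.
\]
A fibre of $\Phi$ modulo $Q_{i-1}$ is a disjoint union of fibres modulo $Q_i$. Each of these that meets $E_i$ occupies a proportion at least $U^{-h}$ of it. Therefore, for every vector $\mathbf{a}$,
\begin{equation}\label{eq:list}
\#\{\Phi(\x)\bmod q_i:\ \x\in E_i,\ \Phi(\x)\equiv\mathbf{a}\ (\mathrm{mod}\ Q_{i-1})\}\leq U^h.
\end{equation}

We claim that for large $Z$ we have
\begin{equation}\label{eq:claim}
\#E_i<\gamma_1\#\Omega\qquad(1\leq i\leq b).
\end{equation}
Granting this, let $E\subset\Omega$ with $\#E\geq\gamma\#\Omega$. At least $\frac\gamma2\#\Omega$ points $\x\in E$ lie in no $E_i$, and each of them satisfies $\pi_b(\x)<U^{-bh}$. So the number of values of $\Phi$ modulo $q$ on $E$ is at least
\[
\frac\gamma2U^{bh}=\frac\gamma2U^{(1-\eta')Rbk-\delta/2},
\]
which proves the proposition.

\medskip
\noindent\emph{Choice of a family of points.}
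Suppose that~\eqref{eq:claim} fails for some $i$. Since $m\mid d!$, the number $r:=Q_{i-1}^{1/m}$ is an integer. It is coprime to $q_i$ and satisfies $r\ll U^{bk/m}$. Fix an integer $T>4Ld/\gamma_1$ and let $\Omega':=\Omega_{2^LN}(s)$.

For $\w\in\Omega'$ and $\bt\in\{1,\dots,T\}^L$, the coordinates of $r\w(\bt)$ are $O(U^{s+bk/m})=o(U^{s'})$. Thus, for large $Z$, at least $\frac{\gamma_1}2\#\Omega$ points $\uu\in\Omega$ satisfy
\begin{equation}\label{eq:good}
\uu+r\w(\bt)\in E_i.
\end{equation}
We may therefore fix $\uu$ such that~\eqref{eq:good} holds for a proportion at least $\gamma_1/2$ of the pairs $(\w,\bt)$. Let $W$ be the set of $\w\in\Omega'$ for which~\eqref{eq:good} holds for at least $\frac{\gamma_1}4T^L$ values of $\bt$. Then $\#W\geq\frac{\gamma_1}4\#\Omega'$.

For $\w\in W$ consider
\[
\psi_\w(\bt):=\Phi(\uu+r\w(\bt))\in\Z[\tau_1,\dots,\tau_L]^R.
\]
Its components have degree at most $d$ in each $\tau_j$. Let $\mathcal{N}$ be the number of different reductions of $\psi_\w$ modulo $q_i$ as $\w$ ranges over $W$. We estimate $\mathcal{N}$ in two ways.

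\medskip
\noindent\emph{The lower bound.}
As a function of $\w$, the tuple $(\psi_\w(\bt))_{\bt\in\{0,\dots,d\}^L}$ consists of $RM$ polynomials of degree at most $d$. Their parts of degree $d$ form the tuple $cr^d\cD^LF$. Since $cr^d$ is coprime to $q_i$, we have a model of $\cD^LF$ modulo $q_i$. The hypothesis, applied with $\gamma_1/4$ and $\delta/(4b)$, gives
\begin{equation}\label{eq:lower}
\mathcal{N}\geq U^{(1-\eta)RMk-\delta/(4b)}.
\end{equation}

\medskip
\noindent\emph{The upper bound.}
Let $\w\in W$. More than $LdT^{L-1}$ points $\bt\in\{1,\dots,T\}^L$ satisfy~\eqref{eq:good}. By the Schwartz--Zippel lemma, no non-zero rational polynomial of degree at most $d$ in each variable vanishes at all of them. Such polynomials form a space of dimension $M$. Hence we can select $M$ points $\bt_1,\dots,\bt_M$ satisfying~\eqref{eq:good} at which the matrix of values of the $M$ monomials has non-zero determinant. This determinant is $O(1)$, so it is coprime to $q_i$ for large $Z$. It follows that $\psi_\w$ modulo $q_i$ is determined by the selected points and by the values $\psi_\w(\bt_1),\dots,\psi_\w(\bt_M)$ modulo $q_i$. There are $O(1)$ possibilities for the selected points.

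Next we reduce modulo $Q_{i-1}=r^m$. In the expansion of $\Phi(\uu+r\z)$ in powers of $\z$, every term of degree at least $m$ has its coefficient divisible by $r^m$. The coordinates of $\w(\bt)$ have degree at most one in each $\tau_j$. Therefore $\psi_\w$ modulo $Q_{i-1}$ has degree less than $m$ in each $\tau_j$, and the number of possibilities for it is at most
\[
Q_{i-1}^{Rm^L}\ll U^{bkRm^L}.
\]
Once it is prescribed, \eqref{eq:list} and~\eqref{eq:good} leave at most $U^h$ possibilities for each of the $M$ values $\psi_\w(\bt_j)$ modulo $q_i$. By the definitions of $h$ and $\eta'$, we conclude that
\[
\mathcal{N}\ll U^{bkRm^L+hM}=U^{(1-\eta)RMk-M\delta/(2b)}.
\]
For large $Z$ this contradicts~\eqref{eq:lower}, and~\eqref{eq:claim} follows.
\end{proof}

\section{Proof of the asymptotic formula}\label{s:proof}

We first iterate Proposition~\ref{prop:step} to obtain Theorem~\ref{thm:values}, and then combine that theorem with \S\ref{s:lines}.

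\subsection{Choosing the parameters}\label{s:param}
Fix $0<\eps<1/10$. For $j\geq0$ let
\[
\mu_j:=(1-\eps)^{(5/3)^j},\qquad m_j:=\max\{1,\lfloor\mu_j(d+1)\rfloor\}.
\]
Let $J$ be the least index with $\mu_J(d+1)<2$. Then $m_J=1$, and
\begin{equation}\label{eq:J}
J\leq\frac{\log\log(d+1)}{\log(5/3)}+O_\eps(1).
\end{equation}
The integers $m_j$ are non-increasing, and they satisfy $\frac12\mu_j(d+1)\leq m_j\leq d$. For $j<J$ we also have $m_j\leq\mu_j(d+1)$. Consequently, for $j<J$,
\[
b_j:=\Big\lceil\frac{m_j}{\eps m_{j+1}}\Big\rceil\leq\frac{2m_j}{\eps m_{j+1}}\leq\frac{4\mu_j}{\eps\mu_{j+1}}=\frac4\eps\mu_j^{-2/3}.
\]
Let $L_j$ be the least positive integer with $4\eps^{-1}\mu_j^{L_j-2/3}\leq2^{-j-1}\eps$. Then
\begin{equation}\label{eq:errors}
\sum_{j<J}b_j\Big(\frac{m_j}{d+1}\Big)^{L_j}\leq\eps.
\end{equation}

The integer $L_j$ depends only on $\eps$ and $j$. Since $\mu_j$ decays doubly exponentially, $L_j=1$ for all $j$ that are large in terms of $\eps$. Thus $\Lambda:=\sum_{j<J}L_j$ is at most $J+O_\eps(1)$. As $1/\log(5/3)<2$, it follows from~\eqref{eq:J} that there is a constant $C_0(\eps)$ such that
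\begin{equation}\label{eq:Lambda}
(d+1)^\Lambda\leq d^{\,2\log\log d+C_0(\eps)}\qquad(d\geq2).
\end{equation}

Finally, define $k_J:=1$ and $k_j:=b_jk_{j+1}$ for $j<J$, and put
\[
s_j:=(1+2\eps)\frac{k_j}{m_j}\qquad(0\leq j\leq J).
\]
For $j<J$ we have $b_jm_{j+1}\geq m_j/\eps$. This gives $s_{j+1}\leq(1+2\eps)\eps k_j/m_j<2\eps k_j/m_j$, and so
\begin{equation}\label{eq:sj}
s_j>s_{j+1}+\frac{b_jk_{j+1}}{m_j}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:values}}\label{s:proofvalues}
Keep the notation of \S\ref{s:param} and assume that $\rho(F)\geq Rd^{\,2\log\log d+C_0(\eps)}$. For $0\leq j\leq J$ let
\[
F^{(j)}:=\cD^{L_0+\dots+L_{j-1}}F^\sharp,
\]
so that $F^{(0)}=F^\sharp$ and $F^{(j+1)}=\cD^{L_j}F^{(j)}$.

The tuple $F^{(J)}$ has $R(d+1)^\Lambda$ components. By Lemma~\ref{lem:rank} and~\eqref{eq:Lambda}, its rank is at least this number. Since $k_J=1$ and $s_J=1+2\eps$, Lemma~\ref{lem:base} shows that $F^{(J)}$ has property $\cP(k_J,s_J,0)$. We now apply Proposition~\ref{prop:step} for $j=J-1,\dots,0$ in turn, with
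\[
(b,k,L,m,s,s')=(b_j,k_{j+1},L_j,m_j,s_{j+1},s_j).
\]
This is permitted by~\eqref{eq:sj}. In view of~\eqref{eq:errors}, we find that $F^\sharp$ has property $\cP(k_0,s_0,\eps)$.

Given a large $P$, define $Z$ by $U^{s_0}=P$. The interval $[Z,2Z]$ contains at least $k_0$ primes, so there is a modulus $q$ of length $k_0$, and $F$ is a model of $F^\sharp$ modulo $q$. A set $E$ as in the theorem has $\#E\geq3^{-N}\gamma\#\Omega_N(s_0)$. Taking $\delta=\eps Rk_0$ in Definition~\ref{def:P}, we obtain
\[
\#F(E)\geq U^{(1-2\eps)Rk_0}=P^{Rm_0(1-2\eps)/(1+2\eps)}.
\]
Now $m_0\geq(1-\eps)(d+1)-1\geq(1-2\eps)d$, and therefore $\#F(E)\geq P^{(1-6\eps)Rd}$. It suffices to prove the theorem for small $\eps$, and for these we may take $C(\eps):=C_0(\eps/6)$.\qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{s:proofmain}
Let $C:=\max\{3,C(1/20)+2\}$ and assume~\eqref{eq:rank}. Then $\rho(f)\geq3$, so the results of \S\ref{s:lines} are available. Theorem~\ref{thm:values} with $\eps=1/20$ applies to $f$. By Lemma~\ref{lem:rank} and the inequality $d+1\leq d^2$, it also applies to the tuple
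\begin{equation}\label{eq:tuple}
(\x,\vv)\longmapsto\big(f(\x+\tau\vv)\big)_{0\leq\tau\leq d}.
\end{equation}
Put $Y:=P^{d/12}$. By Lemma~\ref{lem:small} it is enough to show that $\cE(Y,\infty)$ and $\cE(P^{1/2},Y)$ both have $o(P^n)$ elements.

The values of $f$ on $\cE(Y,\infty)$ are integers of size $O(P^d)$ that are divisible by the square of a prime $p>Y$. The number of such integers is
\[
\ll1+\sum_{p>Y}\frac{P^d}{p^2}\ll P^{11d/12}.
\]
Since $11/12<19/20$, Theorem~\ref{thm:values} gives $\#\cE(Y,\infty)=o(P^n)$.

Suppose next that, for some $\gamma>0$, we have $\#\cE(P^{1/2},Y)\geq\gamma\#\cB$ for arbitrarily large $P$. For such $P$, Lemma~\ref{lem:lines} provides at least $\gamma'P^{2n}$ pairs $(\x,\vv)$ with $g_{\x,\vv}\in\cG(c_1P^d,Y,T)$. Here $T$ and $\gamma'$ do not depend on $P$. The value of~\eqref{eq:tuple} is determined by $g_{\x,\vv}$, so Theorem~\ref{thm:values} yields
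\[
\#\cG(c_1P^d,Y,T)\geq P^{\frac{19}{20}d(d+1)}.
\]
On the other hand, $(d+3)/2\leq\frac56(d+1)$ for $d\geq2$. Lemma~\ref{lem:count} therefore gives
\[
\#\cG(c_1P^d,Y,T)\ll_TP^{\frac{d(d+3)}2+\frac{d^2}{12}}\leq P^{\frac{11}{12}d(d+1)}.
\]
These two bounds are incompatible for large $P$. Hence $\#\cE(P^{1/2},Y)=o(P^n)$, and the proof is complete.\qed

\section{The leading constant}\label{s:const}

The factor of $c_f$ at $p$ is the Haar measure of the set of $\x\in\Z_p^n$ with $p^2\nmid f(\x)$. We finish by determining when $c_f$ is positive, and by counting the square-free values without multiplicity.

\begin{theorem}\label{thm:const}
Let $f$ satisfy the assumptions of Theorem~\ref{thm:main}.
\begin{enumerate}
\item The product $c_f$ converges absolutely.
\item We have $c_f>0$ if and only if there is no prime $p$ such that $p^2\mid f(\x)$ for all $\x\in\Z^n$.
\item Suppose that $c_f>0$ and that also $\rho(f)\geq d^{\,2\log\log d+C(\eps)}$ for some $\eps>0$. Then, for large $P$, the polynomial $f$ takes at least $P^{(1-\eps)d}$ distinct square-free values on $\Z^n\cap[-P,P]^n$.
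\end{enumerate}
\end{theorem}

\begin{proof}
Lemma~\ref{lem:small} gives $\nu(p^2)/p^{2n}\ll p^{-2}$, which proves (1). An absolutely convergent product vanishes only if one of its factors does, and the factor at $p$ vanishes exactly when $\nu(p^2)=p^{2n}$. This proves (2). For (3), Theorem~\ref{thm:main} shows that the set of $\x\in\cB$ with $f(\x)$ square-free has at least $c_fP^n$ elements for large $P$. We apply Theorem~\ref{thm:values} to this set.
\end{proof}

\begin{remark}
Under~\eqref{eq:rank} we have shown that $\#\cE(y,\infty)\ll P^n/y+o(P^n)$ for each fixed $y$. Since $p^k\mid f(\x)$ implies $p^2\mid f(\x)$ for $k\geq2$, the proof of Lemma~\ref{lem:small} also shows that the $k$-free values of $f$ have density $\prod_p(1-\nu(p^k)p^{-kn})$ for every $k\geq2$.
\end{remark}

\end{document}
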